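\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\cor}[1]{\left\langle #1 \right\rangle}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\gB}{g_{\rm B}}

\title{Conformal perturbation theory to all orders:\\ renormalisability and convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Perturbations of unitary two-dimensional conformal field theories with discrete spectrum are studied to all orders, with and without boundaries. Assuming the sewing axioms, we prove that every perturbation by relevant and marginal bulk and boundary fields is renormalisable. For relevant perturbations the renormalised series has a non-zero radius of convergence in finite volume. The same holds, for a suitable choice of couplings, if the perturbation is exactly marginal order by order. The bulk and boundary scaling dimensions are then eigenvalues of matrices that are holomorphic in the modulus. The proofs rest on a bound for $n$-point functions, uniform in $n$, which follows from reflection positivity. As an example, we recover the known first order shift of the boundary dimensions.
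\end{abstract}

\section{Introduction}

Much of what is known about two-dimensional field theories near a critical point comes from conformal perturbation theory. Relevant perturbations describe the onset of renormalisation group (RG) flows \cite{Zam,Cardy}, while marginal ones describe the motion in the moduli space of a string background. In the presence of a boundary, a bulk modulus may trigger a boundary flow \cite{FGK}. Even if it does not, it changes the spectrum of boundary fields.

Two properties of the expansion are usually taken for granted: that its divergences can be removed by local counterterms, and that the resulting series converges. For the combined bulk-boundary problem, the first property was established at quadratic order by Gaberdiel, Konechny and Schmidt-Colinet \cite{GKS}, who also determined the first order change of a boundary dimension under a bulk modulus. They pointed to overlapping divergences as the obstacle at higher orders and left the general case open. Further low order results can be found in \cite{Behan,BBR,KS,RvR}.

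Several frameworks for arbitrary order exist. Infrared finiteness was shown in \cite{GM} under assumptions on the ultraviolet renormalisation. A finite recursion for the coefficients of the operator product expansion (OPE) was proven for $\phi^4$ theory \cite{HH} and postulated for general theories \cite{Hollands}. Closed string field theory organises marginal and nearly marginal bulk deformations in a form that is finite at each order \cite{MSWY}, and a cohomological approach was proposed in \cite{GGL}. These works treat formal series. Convergence is known in special situations, in particular for explicitly solvable deformations, for certain strongly relevant perturbations \cite{CF}, and for the sine-Gordon model \cite{Froehlich,DH}. For general relevant perturbations it is expected (see {\it e.g.}\ \cite{Ravanini}), and for exactly marginal ones it is described in \cite{DGS} as a long-standing conjecture. We are not aware of a general proof of either property.
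\smallskip

In this paper we prove both for unitary theories with discrete spectrum that satisfy the sewing axioms. We use the point splitting cut-off of \cite{GKS} and work in finite volume. We show the following.
\begin{itemize}
\item Perturbations by relevant and marginal bulk and boundary fields are renormalisable to all orders, with the counterterms predicted by power counting.
\item For relevant perturbations, however close to marginality, the renormalised series has a non-zero radius of convergence.
\item A perturbation that is exactly marginal to all orders can be realised by a convergent series. The shift of \cite{GKS} is the first term of a convergent expansion of the dimension matrix.
\end{itemize}

The main step is to show that an $n$-point function is bounded by a product of one factor per field, which depends only on the dimension of the field and the distance to its nearest neighbour. This extends Onsager's electrostatic inequality \cite{Onsager} from the Coulomb gas to all theories of our class. The proof combines chessboard estimates \cite{FILS} with an average over dyadic grids, an idea taken from harmonic analysis \cite{NTV}. The bound allows us to define an exact RG transformation that is holomorphic on a Banach space. Here we borrow the polymer methods of constructive field theory \cite{BY,GMR}, with the OPE replacing Gaussian integration. Renormalisability then follows by an argument of the type introduced by Polchinski \cite{Polchinski}, in which overlapping divergences need no separate treatment.
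\medskip

The plan of the paper is the following. Section~2 contains our assumptions and the bound on correlation functions. In section~3 we construct the RG transformation. Section~4 derives renormalisability (section~4.1), and convergence for relevant (section~4.2) and exactly marginal perturbations (section~4.3). Some examples are discussed in section~5.

\section{A uniform bound on correlation functions}

\subsection{Assumptions and notation}

Consider a conformal field theory with one conformal boundary condition. Let $O_a$ run over an orthonormal basis of bulk and boundary fields, descendants included, of definite scaling dimension $\Delta_a$ and, in the bulk, definite spin. We put $y_a=2-\Delta_a$ for bulk fields and $y_a=1-\Delta_a$ for boundary fields. If $z$ is a bulk point, the {\it disc} $D(z,r)$ is an open disc of radius $r$ that fits inside the surface. If $z$ is a boundary point, it is a half disc including its diameter.

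We assume the usual axioms of a compact unitary theory \cite{Segal,Lewellen}, in the following form.
\begin{itemize}
\item[(A1)] The bulk and the boundary fields form unitary representations of the conformal algebra. In each sector the identity is the only field of dimension zero, and $\sum_a q^{\Delta_a}<\infty$ for $0<q<1$. Bulk spins are integers.
\item[(A2)] Conformally covariant correlators exist on the plane, the half plane, rectangular tori and flat cylinders. The fields inside a disc may be replaced by the state they create on it. If states are inserted on discs with disjoint closures, the correlator, as well as the state created on a larger disc, is a bounded multilinear function of these states, locally uniformly in the geometry.
\item[(A3)] Torus and cylinder amplitudes can be computed in the operator formalism with either direction as time. Reflection in a time slice gives the adjoint.
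\end{itemize}
For a derivation of the genus zero OPE properties from vertex algebra theory see \cite{Moriwaki}.

The norm of the state created by a product of fields $F$ on a disc $D$ is $\|F\|_D^2=\cor{\theta(F)F}$, where $\theta$ is the antilinear reflection in the circle bounding $D$. In particular $\|O_a(z)\|_{D(z,r)}=r^{-\Delta_a}$. These norms are M\"obius invariant. They do not increase when the disc is enlarged, since nested discs can be made concentric and $\Delta_a\geq 0$.

As an infrared regulator we use the cylinder $\Sigma$ of circumference and height $R$, with the given boundary condition at both ends. Correlators are normalised by $\cor{1}=1$. The letter $C$ denotes constants that may change from line to line.

\subsection{The bound from reflection positivity}

We claim that {\it there is a constant $\kappa_0\geq1$ such that, for any $n$ and any disjoint discs $D(z_i,r_i)$,
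\begin{equation}\label{stab}
\bigl|\cor{O_{a_1}(z_1)\cdots O_{a_n}(z_n)}\bigr|\leq \prod_{i=1}^n\Bigl(\frac{\kappa_0}{r_i}\Bigr)^{\Delta_{a_i}}
\end{equation}
on $\Sigma$ (with $r_i\leq R/2$), on the half plane and on the plane.} The last two cases follow from the first by taking $R\to\infty$ and using the OPE. We therefore work on $\Sigma$, set $R=1$, and omit all identity fields.

\subsubsection{Norms on boxes}

Let $Q=I\times[t',t]$ be a box, where $I$ is an arc of length $1/M$ and $M$ is a power of $2$. Let $F$ be a product of fields in $Q$ which avoid its edges, apart from the physical boundary. Successive reflections in the vertical edges produce $M$ copies of $F$ around the cylinder. They define an operator $T(F)$ that propagates from height $t'$ to height $t$, with Hamiltonian $H=2\pi(L_0+\bar L_0)\geq0$. If $Q$ touches a boundary we include the boundary state $|B\rangle$, so that $T(F)$ is a vector. We define
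\begin{equation}
[F]_Q=\|T(F)\|^{1/M}\ .
\end{equation}
This quantity has four properties.
\smallskip

\noindent (i) {\it If $Q$ is cut horizontally into $Q_1$ and $Q_2$, then $[F_1F_2]_Q\leq[F_1]_{Q_1}[F_2]_{Q_2}$.} This holds because $T(F_1F_2)$ is the product of $T(F_1)$ and $T(F_2)$.
\smallskip

\noindent (ii) {\it The same inequality holds if $Q$ is cut vertically into equal halves.} For a bulk box, $\Tr (T^\dagger T)^p$ is a torus amplitude times a Casimir factor which depends only on $p$ and $t-t'$. Horizontal and vertical reflections commute because the spins are integers. In the crossed channel the amplitude is therefore $\Tr(S_1S_2S_2^\dagger S_1^\dagger\cdots)$, with $M$ factors of each type, where $S_i$ represents a column of $2p$ reflected copies of $F_i$. H\"older's inequality bounds its modulus by $\prod_i(\Tr(S_i^\dagger S_i)^M)^{1/2}$. Returning to the original channel, we obtain
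\begin{equation}
\Tr (T^\dagger T)^p\leq\prod_{i=1,2}\Bigl(\Tr \bigl(T(F_i)^\dagger T(F_i)\bigr)^p\Bigr)^{1/2}\ ,
\end{equation}
where $T(F_i)$ contains $2M$ copies of $F_i$. Taking the $2pM$-th root and letting $p\to\infty$ gives the claim. For a boundary box the same argument applies directly to the cylinder amplitude $\|T\|^2$, with the trace taken in the open channel.
\smallskip

\noindent (iii) {\it An empty bulk box has $[1]_Q=1$. An empty boundary box of height $t\leq1$ has $[1]_Q\leq e^{C_0|I|/t}$.} Indeed,
\begin{equation}
\|e^{-tH}|B\rangle\|^2\leq \mathrm{Tr}_{\rm open}\,e^{-\frac{\pi}{2t}(L_0-\frac{c}{24})}\leq e^{2C_0/t}\ .
\end{equation}

\noindent (iv) {\it Let $M\geq2$, and let $Q$ be a bulk square containing a bulk point $z$, or a boundary box of height between $|I|$ and $2|I|$ containing a boundary point $z$. If $d$ is the distance from $z$ to the non-physical edges of $Q$, then $[O_a(z)]_Q\leq C(2/d)^{\Delta_a}$.} Since $c\geq0$, the crossed channel gives
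\begin{equation}
\|T\|^2\leq\Tr T^\dagger T\leq \Tr(S^\dagger S)^{M/2}\leq(\Tr S^\dagger S)^{M/2}\ .
\end{equation}
Hence $[O_a(z)]_Q^4$ is bounded by the four-point amplitude on the torus or cylinder made of four copies of $Q$. Rescale to $|I|=1$. On the torus the points lie at $(\pm d,\pm d')$ relative to a corner, with $d\leq d'\leq\frac12$, up to exchanging the axes. Surround each point by a disc of radius $d/2$. If $d<d'/10$, merge each close pair into a state on a disc of radius $2d$, and enlarge this disc to radius $d'/2$. If $d'<1/10$, merge all states in the same way into one state on a disc of radius $1/2$. Up to scale, only compact families of geometries occur in these steps and in the final amplitude. Thus (A2) gives the bound $C(2/d)^{4\Delta_a}$. On the cylinder only the first type of merging is needed.

\subsubsection{Averaging over grids}

Fix $u,v\in[0,1)$. For $k\geq2$, the grid of level $k$ consists of the vertical lines $x\in u+2^{-k}\mathbb{Z}$, and of those horizontal lines $y\in v+2^{-k}\mathbb{Z}$ whose distance from both boundaries is at least $2^{-k}$. Each grid refines the previous one. Its boxes are squares, except that the boundary boxes have a height $t_k\in[2^{-k},2^{1-k})$. For almost all $(u,v)$ no $z_i$ lies on a grid line.

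Let $k_i$ be the smallest integer with $2^{-k_i}\leq r_i/4$, and let $Q_i$ be the box of level $k_i$ that contains $z_i$. Then $Q_i\subset D(z_i,r_i)$, so the $Q_i$ are disjoint, and each is of the type considered in (iv).

Let $Q$ be a box of level $k$ that is not strictly contained in any $Q_i$. Denote by $F_Q$ the product of its $n_Q$ fields, and put $\Pi_Q=\prod_{z_i\in Q}[O_{a_i}(z_i)]_{Q_i}$. For a bulk box, repeated use of (i)--(iii) gives $[F_Q]_Q\leq\Pi_Q$. For a boundary box $Q=I\times[0,t_k]$ we show, by downward induction on $k$, that
\begin{equation}\label{lazy}
[F_Q]_{I\times[0,t]}\leq e^{C_0|I|/t}\,e^{2C_0n_Q}\,\Pi_Q\qquad (t_k\leq t\leq1)\ .
\end{equation}
This is clear if $Q$ is empty or equal to some $Q_i$. Otherwise there are two cases. If no field lies above height $t_{k+1}$, we halve $I$, keep $t$, and apply the induction hypothesis. If some field does, we first cut at height $t_{k+1}$. The upper part consists of bulk boxes and an empty strip. The two halves of the lower part produce the factor $e^{C_0|I|/t_{k+1}}\leq e^{2C_0}$, which we charge to one of the fields in the upper part. This proves (\ref{lazy}).

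We now cut $\Sigma$ into the boxes of level $2$ and apply (iv). This gives
\begin{equation}
\bigl|\cor{O_{a_1}(z_1)\cdots O_{a_n}(z_n)}\bigr|\leq C^{n+1}\prod_i(2/d_i)^{\Delta_{a_i}}\ ,
\end{equation}
where $d_i$ is the distance from $z_i$ to the non-physical edges of $Q_i$. If $(u,v)$ is uniformly distributed, so is the position of $z_i$ in its box (along the boundary, if $z_i$ is a boundary point). The mean of $\log(r_i/d_i)$ is then bounded by a constant. Hence there is a choice of $(u,v)$ for which
\begin{equation}
\sum_i\Delta_{a_i}\log(r_i/d_i)\leq C\sum_i\Delta_{a_i}\ .
\end{equation}
Since the $\Delta_{a_i}$ are bounded away from zero, all constants can be absorbed into $\kappa_0$. This proves (\ref{stab}).
\smallskip

For a theory without boundary we take $\Sigma$ to be the square torus. We then use dyadic squares throughout, and replace the operator norm by the Schatten norm of index $1/(t-t')$. Property (i) becomes H\"older's inequality, (ii) holds with $2p=1/(t-t')$, (iv) is unchanged, and the empty boxes together contribute at most $\Tr e^{-H}$. Everything below applies to this case once the boundary terms are dropped.

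\subsection{A bound on operator product coefficients}

For a constant $\kappa\geq\kappa_0$ and a disc $D=D(z,r)$ we write
\begin{equation}
O_a[D]=(r/\kappa)^{\Delta_a}O_a(z)\ .
\end{equation}
A {\it monomial} is a product of such fields with disjoint discs. Monomials go to monomials under dilatations, and (\ref{stab}) says that $|\cor{F}|\leq1$ for each of them.

{\it If $\kappa$ is large enough, every monomial $F$ whose discs lie within distance $r/(10\kappa)$ of $z$ has an expansion}
\begin{equation}\label{ope}
F=\sum_a f_a\,O_a[D(z,r)]\ ,\qquad |f_a|\leq2^{-\Delta_a}\ .
\end{equation}
In particular $\sum_a|f_a|\leq C_1\equiv\sum_a2^{-\Delta_a}$, however many fields $F$ contains.

To see this, put $t=r/(10\kappa)$ and let $\theta$ be the reflection in the boundary of $D'=D(z+2t,3t)$. Then $D(z,t)\subset D'\subset D(z,5t)$, and $\theta$ stretches distances in $D(z,t)$ by a factor between $1$ and $9$. If $D(z_i,r_i)$ are the discs of $F$, the discs $D(\theta z_i,r_i)$ are therefore disjoint and lie outside $D'$. Moreover, $\theta$ maps $D(z_i,r_i/18\kappa_0)$ into $D(\theta z_i,r_i/2\kappa_0)$. Thus the coefficient of $O_{a}(\theta z_i)$ in $\theta O_{a_i}(z_i)$ is at most $(18\kappa_0/r_i)^{\Delta_{a_i}}(r_i/2\kappa_0)^{\Delta_a}$ in modulus. Applying (\ref{stab}) to $\cor{\theta(F)F}$, we find
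\begin{equation}
\|F\|^2_{D(z,5t)}\leq\|F\|^2_{D'}\leq\prod_{i:\,\Delta_{a_i}>0}C_1\bigl(18\kappa_0^2/\kappa^2\bigr)^{\Delta_{a_i}}\leq1
\end{equation}
for large $\kappa$. The coefficient of $O_a(z)$ in $F$ is then at most $(5t)^{\Delta_a}$, which is (\ref{ope}). We fix such a $\kappa$ from now on.

\section{An exact Wilsonian scheme}

\subsection{The blocking transformation}

Put $\rho=20\kappa$ and $L=50\kappa\rho$. A {\it standard disc} has radius $1$ if it is centred in the bulk and radius $\rho$ if it is centred on the boundary. A {\it polymer} $X$ consists of an ordered list of $|X|$ standard discs with connected union, called its body, together with a monomial $F_X$ whose discs lie in the body. If $|X|=1$ we require $F_X=O_a[D]$, where $D$ is the disc of $X$.

An {\it activity} is a complex measure $K$ on the set of polymers for which
\begin{equation}\label{norm}
\|K\|=\sup_z\int|K|(dX)\,A^{|X|}\,{\bf 1}\bigl[X\hbox{ has a centre within distance $1$ of $z$}\bigr]
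\end{equation}
is finite. The constant $A\geq e$ will be chosen large. On a cylinder we define
\begin{equation}\label{Z}
Z(K)=\sum_{n\geq0}\frac1{n!}\int K(dX_1)\cdots K(dX_n)\,{\bf 1}[\hbox{bodies disjoint}]\,\cor{F_{X_1}\cdots F_{X_n}}\ .
\end{equation}
By (\ref{stab}), $Z$ is holomorphic and $|Z(K)|\leq\exp(C\cdot\hbox{area}\cdot\|K\|)$.

The {\it closure} $\bar X$ of a polymer is constructed as follows. We go through the centres in order, and retain a centre if its distance from all previously retained ones is at least $4\rho$. We then divide all lengths by $L$. Around each retained centre we draw a unit disc if it fits into the surface. Otherwise we draw the standard half disc around the nearest boundary point.

Every old disc lies within distance $5\rho$ of a retained centre, and $5\rho/L=1/(10\kappa)$. Hence $\bar X$ is connected and covers the rescaled body. If $|\bar X|=1$, the rescaled monomial can be expanded on this disc by (\ref{ope}); for a half disc we use $\rho/(10\kappa)=2$. Finally,
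\begin{equation}\label{half}
|\bar X|\leq|X|/2\qquad\hbox{if }|X|\geq2\ .
\end{equation}
Indeed, by connectedness each retained centre has another centre at distance less than $2\rho$. These neighbours are not retained, and they are distinct.

A {\it cluster} is a tuple $(X_1,\dots,X_n)$ of polymers with disjoint bodies, such that the union of the closures is connected. It determines a new polymer, whose discs are those of $\bar X_1,\dots,\bar X_n$ and whose monomial is the rescaled product of the $F_{X_i}$. If there is only one new disc, we expand the monomial by (\ref{ope}). We define $\cR(K)$ to be the image of $\sum_{n\geq1}K^{\otimes n}/n!$, restricted to clusters, under this operation.

Every configuration in (\ref{Z}) decomposes uniquely into clusters with mutually disjoint closures. Conversely, disjoint closures imply disjoint bodies. Therefore
\begin{equation}\label{exact}
Z_{\Sigma}(K)=Z_{\Sigma/L}(\cR(K))\ ,
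\end{equation}
where the sums converge absolutely by the estimates below. We shall only use cylinders of size at least $100\rho$.

\subsection{Analyticity}

Write $K=(V,U)$, where $V$ is supported on polymers with one disc and $U$ on the others. Clusters with $n\geq2$ have at least two discs. Hence $\cR(K)=(V',U')$, where $V'$ is linear in $K$ and
\begin{equation}\label{U}
U'=\mathcal{S}U+\mathcal{N}(V,U)\ .
\end{equation}
Here $\mathcal S$ is linear and $\mathcal N$ is the sum of the terms with $n\geq2$. We claim that {\it $\cR$ is holomorphic in a ball around $K=0$, and $\|\mathcal S\|\leq CL^2/A$, with bounds independent of the size of the surface.}

If $\bar X$ has a centre within distance $1$ of $z$, then $X$ has a centre within distance $2L$ of $Lz$. This region is covered by $CL^2$ unit discs. Thus the terms with $n=1$ are bounded by $CC_1L^2\|K\|$, and (\ref{half}) gives the extra factor $1/A$ in $\mathcal S$.

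For $n\geq2$ we use the standard tree estimate. By (\ref{half}) we have $(eA)^{|\bar X|}\leq eA^{|X|}$, and hence
\begin{equation}
\eta\equiv\sup_z\int|K|(dX)(eA)^{|\bar X|}\,{\bf 1}\bigl[\bar X\hbox{ has a centre within $2\rho$ of $z$}\bigr]\leq C\rho^2L^2\|K\|\ .
\end{equation}
We drop the disjointness condition and bound the connectedness condition by a sum over spanning trees. The root is a polymer that has the centre required in (\ref{norm}), and it can be chosen in $n$ ways. We integrate from the leaves towards the root. A polymer with $d$ children produces a factor $|\bar X|^d\leq d!\,e^{|\bar X|}$, so a tree contributes at most $\eta^n\prod_id_i!$. There are at most $(n-1)!/\prod_id_i!$ trees with given $(d_i)$, and at most $4^n$ sequences $(d_i)$. The $n$-th term of $\cR$ therefore has norm at most $(4\eta)^n$. This proves the claim. We choose $A$ so that $\|\mathcal S\|\leq\frac12$.

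\subsection{The linearised transformation and the cut-off theory}

The transformation is {\it local}: the new activity of polymers lying in an open set only depends on the old activity of polymers lying in the corresponding set. It also commutes with isometries, which act on fields with spin by phases.

Let $\mathcal K$ be the Banach space of pairs $(K^{\rm bulk},K^{\partial})$. Here $K^{\rm bulk}$ is an activity on the plane that is invariant under translations and rotations. The activity $K^\partial$ lives on polymers of the half plane with at least one half disc, and is invariant under translations along the boundary. The pair defines an activity on the half plane, namely $K^\partial$ plus the restriction of $K^{\rm bulk}$ to the polymers that fit. By locality $\cR$ acts on $\mathcal K$, and the new $K^{\rm bulk}$ does not depend on $K^\partial$.

The one-disc part of an element of $\mathcal K$ is a set of constant couplings, one for each spinless bulk field and each boundary field. We write $e_a$ for the activity in which $O_a$ has unit coupling. The derivative $\Lambda=\cR'(0)$ is triangular with respect to the decomposition into $U$, bulk couplings and boundary couplings. Its diagonal blocks are $\mathcal S$ and the diagonal matrices with entries $L^{y_a}$. Outside the disc $|\zeta|\leq\frac12$, the spectrum of $\Lambda$ therefore consists of finitely many eigenvalues $L^{y_a}$, with the multiplicities of the fields.

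We label the relevant and marginal couplings by $\alpha$. The corresponding fields are primary by unitarity, and they include the bulk and the boundary identity. For $y\geq0$, let $E_y$ be the span of the $e_\alpha$ with $y_\alpha\geq y$. Let $P_y$ be the spectral projection of $\Lambda$ for the eigenvalues $\geq L^y$, and put $P=P_0$.
\smallskip

Now fix a renormalisation scale $l\leq R/(100\rho)$ and put $l_j=L^jl$. We write the cut-off as
\begin{equation}
\epsilon=2s\,l_{-N-1}\ ,\qquad L^{-1}<s\leq1\ ,
\end{equation}
so that $\epsilon\to0$ means $N\to\infty$ with arbitrary $s$. The regularised partition function is
\begin{equation}
Z_\epsilon=\cor{e^{\delta S}}_\Sigma\ ,\qquad \delta S=\sum_\alpha \gB^\alpha\, l_{-N}^{-y_\alpha}\int O_\alpha\ .
\end{equation}
In the expansion of the exponential any two fields, identities included, are kept at least $\epsilon$ apart, and bulk fields are kept at least $\epsilon/2$ from the boundary.

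In units of $l_{-N-1}$ this is a gas of the form (\ref{Z}) whose polymers are single discs of radius $s$. The blocking step applies to it without change, and yields an activity $K_{-N}=\iota_s(\gB)$. The map $\iota_s$ is holomorphic near zero, with bounds uniform in $s$. Its derivative $\iota_s'$ at zero maps $e_\alpha$ to $e_\alpha$, plus boundary couplings if $\alpha$ is a bulk field. Since $P_y$ is triangular, the coordinates along $E_y$ identify its range with $E_y$, and in these coordinates $P_y\iota_s'$ is triangular with unit diagonal. Hence
\begin{equation}\label{transv}
P_y\iota'_s:E_y\to{\rm ran}\,P_y\quad\hbox{is invertible, uniformly in $s$.}
\end{equation}

We define $K_{j+1}=\cR(K_j)$ for $-N\leq j<0$. This can be done both in $\mathcal K$ and on the cylinders $\Sigma/l_j$. Within a standard disc the cylinder cannot be distinguished from the plane or half plane. By locality, {\it the one-disc part $V_j$ on the cylinder is therefore the same as in $\mathcal K$.} The remaining part $U_j$ is determined by (\ref{U}), and (\ref{exact}) gives
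\begin{equation}\label{Zeps}
Z_\epsilon=Z_{\Sigma/l}(V_0,U_0)\ .
\end{equation}

\subsection{Insertions of local fields}\label{marks}

To treat correlators, we insert fields of dimensions $\Delta_i$ at points $w_1,\dots,w_k$, with sources $\tau_i$. We choose $l$ such that $100\rho\,l$ is smaller than the distances between the points, and than the distances of the bulk points from the boundary. The inserted fields are point-split like all others. They are thus additional polymers of the bare gas, and we give them marks $i=1,\dots,k$. Marks are inherited under blocking, and in each cluster we list the marked polymers first. None of the above estimates is affected.

Two polymers with the same mark overlap. Hence $Z$ is of at most first degree in each $\tau_i$, and the correlator is the coefficient of $\tau_1\cdots\tau_k$. A one-disc polymer carries at most one mark, and a polymer whose only mark is $i$ has $w_i$ as its first centre. On the plane or half plane, the activity $J$ of such polymers evolves linearly,
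\begin{equation}
J_{j+1}=M(K_j)\,J_j\ ,
\end{equation}
where $M(K)$ is a bounded operator that is holomorphic in $K\in\mathcal K$. The operator $M(0)$ is again triangular. It multiplies $O_a(w_i)$ by $L^{-\Delta_a}$, and its multi-disc block has norm at most $CL^2/A$. The analogue of (\ref{transv}) holds, since at $\gB=0$ the first blocking step leaves an inserted field unchanged.

At each step we may multiply all activities with mark $i$ by a constant, as this only changes the normalisation of the inserted field. If we choose the constant to be $L^{\Delta_i+1}$, then $\tau_i$ behaves like a coupling with $y=1$. Given the $\Delta_i$, we take $A$ so large that $\|\mathcal S\|\leq\frac12$ still holds after this multiplication. The value of $A$ only enters the norm, and no Taylor coefficient below depends on it.

\section{Bulk-boundary perturbations to all orders}

\subsection{Renormalisability}\label{ren}

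We introduce renormalised couplings $g^\alpha$. For a monomial $g^m=\prod_\alpha(g^\alpha)^{m_\alpha}$ we put $y_m=\sum_\alpha m_\alpha y_\alpha$. Our first main result is the following.

{\it There are formal power series $\gB^\alpha(g)$, depending on $\epsilon/l$ but not on $R$, such that every Taylor coefficient of $Z_\epsilon$ has a finite limit as $\epsilon\to0$. To first order $\gB^\alpha=L^{-Ny_\alpha}g^\alpha$, apart from boundary counterterms linear in the bulk couplings. The monomial $g^m$ occurs in $\gB^\alpha$ only if $y_\alpha\geq y_m$, and its coefficient is $O\bigl((\epsilon/l)^{y_m}|\log(\epsilon/l)|^p\bigr)$ for some $p$. The bulk counterterms do not involve boundary couplings. All correlators of local fields are finite as well, once each inserted field is allowed to mix with fields of equal or lower dimension.}

To prove this we expand
\begin{equation}
K_j=\sum_mg^mL^{jy_m}k^m_j\ ,\qquad \gB=\sum_mg^mL^{-Ny_m}b^m\ ,\qquad b^m\in E_{y_m}\ .
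\end{equation}
We impose the renormalisation conditions
\begin{equation}\label{rc}
P_{y_m}k_0^m=\begin{cases}P_{y_\alpha}e_\alpha&\hbox{if }g^m=g^\alpha\ ,\\ 0&\hbox{otherwise.}\end{cases}
\end{equation}
We show by induction on the degree of $m$ that these conditions determine $b^m$, that
\begin{equation}\label{ind}
\|b^m\|\leq C(1+N)^p\ ,\qquad\|k^m_j\|\leq C(1+|j|)^p\ ,
\end{equation}
with $C$ and $p$ depending on $m$ but not on $\epsilon$, and that $k_j^m$ converges for fixed $j$ as $\epsilon\to0$.

Fix $m$, and abbreviate $k_j=k_j^m$, $\hat\Lambda=L^{-y_m}\Lambda$, $P_+=P_{y_m}$ and $P_-=1-P_+$. The RG equation reads $k_{j+1}=\hat\Lambda k_j+n_j$, where $n_j$ is a fixed polynomial in the coefficients of lower degree at step $j$. Similarly, $k_{-N}$ equals $\iota_s'b^m$ plus a polynomial in the $b^{m'}$ of lower degree. We solve the $P_+$ component starting from $j=0$, and the $P_-$ component starting from $j=-N$:
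\begin{align}
P_+k_j&=\hat\Lambda^{j}P_+k_0-\sum_{i=j}^{-1}\hat\Lambda^{j-i-1}P_+n_i\ ,\label{up}\\
P_-k_j&=\hat\Lambda^{j+N}P_-k_{-N}+\sum_{i=-N}^{j-1}\hat\Lambda^{j-i-1}P_-n_i\ .\label{down}
\end{align}
On the finite-dimensional range of $P_+$, the negative powers of $\hat\Lambda$ grow at most polynomially. Thus (\ref{up}) obeys the required bound, and it converges for fixed $j$. At $j=-N$ it determines $b^m$ through (\ref{transv}), which gives the first bound in (\ref{ind}).

On the range of $P_-$ we have $\|\hat\Lambda^n\|\leq Cq^n$ for some $q<1$. The first term in (\ref{down}) is therefore at most $Cq^{j+N}(1+N)^p$. This tends to zero for fixed $j$. It is also bounded by $C(1+|j|)^p$, because $1+N\leq(1+j+N)(1+|j|)$. The sum in (\ref{down}) obeys a bound of the same form, and it converges by dominated convergence. This completes the induction. The limit does not depend on $s$.

On the cylinder, $V_j$ is the same as in $\mathcal K$. The coefficients of $U_j$ obey (\ref{down}), with $P_-$ omitted and with the powers of $\hat\Lambda$ replaced by products of the operators $L^{-y_m}\mathcal S$. These operators have norm at most $\frac12$, so the same induction applies. The claim for $Z_\epsilon$ now follows from (\ref{Zeps}). The bulk counterterms are fixed by the closed recursion for $K^{\rm bulk}$, and hence do not involve boundary couplings.

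Finally, we include the sources $\tau_i$ among the couplings as in section~\ref{marks}. For a monomial containing one source the argument is the same, with $L^{\Delta_i+1}M(0)$ in place of $\Lambda$. The counterterm for $\tau_ig^m$ is a field at $w_i$ of dimension at most $\Delta_i-y_m$. Monomials with several sources occur only in $U_j$, and need no counterterm. This proves the result.

\subsection{Convergence for relevant perturbations}\label{rel}

Suppose now that all marginal $g^\alpha$ vanish. Since $y_\alpha\leq2$, there are only finitely many counterterms, and $\gB$ is a polynomial in $g$. Our second main result is that {\it there is a ball around $g=0$ on which $Z_\epsilon$ converges uniformly, as $\epsilon\to0$, to a holomorphic function. The same holds for each correlator of local fields. In particular, the renormalised perturbation series has a non-zero radius of convergence.}

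We work on the cylinder and count the sources among the $g$. Let $y_*>0$ be the smallest exponent of the couplings present, and put $\omega=L^{y_*/2}$. By (\ref{ind}), a Taylor coefficient of $K_j$ of degree $d$ is bounded by $C_d\,\omega^{jd}$, uniformly in $\epsilon$. Similarly $|\gB|\leq C\omega^{-N}|g|$ whenever $\omega^{-N}|g|\leq1$.

Let $\Theta\geq1$ be a Lipschitz constant of $\cR$ on a small ball, and choose $n\geq2$ with $\omega^n\geq2\Theta$. Denote by $\hat K_j$ the Taylor polynomial of $K_j$ of degree $n-1$. The function $\cR(\hat K_j)-\hat K_{j+1}$ vanishes to order $n$ at $g=0$. It is holomorphic and uniformly bounded as long as $\omega^j|g|$ is below a fixed constant. The Schwarz lemma therefore gives
\begin{equation}
\|\cR(\hat K_j)-\hat K_{j+1}\|\leq C(\omega^j|g|)^n\ ,
\end{equation}
and in the same way $\|K_{-N}-\hat K_{-N}\|\leq C(\omega^{-N}|g|)^n$. As long as $K_j$ and $\hat K_j$ lie in the ball, we have
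\begin{equation}
\|K_{j+1}-\hat K_{j+1}\|\leq\Theta\,\|K_j-\hat K_j\|+C(\omega^j|g|)^n\ .
\end{equation}
Since $\Theta+1\leq\omega^n$, induction yields $\|K_j-\hat K_j\|\leq C(\omega^j|g|)^n$ with the same $C$. For $|g|$ below a constant independent of $\epsilon$, the trajectory thus stays in the ball up to $j=0$.

By (\ref{Zeps}), the functions $Z_\epsilon(g)$ are holomorphic and uniformly bounded on a fixed ball. Their Taylor coefficients converge by section~\ref{ren}. Hence they converge uniformly on every smaller ball, as claimed.

\subsection{Exactly marginal perturbations}\label{marg}

We first need to say what exact marginality means in our scheme. The limit in section~\ref{ren} is a formal solution $K_j(g)$, $j\leq0$, of the RG equation, whose coefficients grow at most polynomially in $|j|$. By (\ref{up}) and (\ref{down}) with $P_+=P$ and $N=\infty$, such a solution is determined by $PK_0$. The linear part of $g\mapsto PK_0(g)$ sends $e_\alpha$ to $P_{y_\alpha}e_\alpha$, and is invertible by triangularity. Hence there is a unique formal map $f$ with
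\begin{equation}
K_j(f(g))=\cR(K_j(g))\ .
\end{equation}
It expresses the couplings at the scale $Ll$ in terms of those at the scale $l$, and is thus the integrated form of the beta functions. We call a formal curve $g(\lambda)$ through the origin {\it exactly marginal} if the couplings do not run, {\it i.e.}\ if $f(g(\lambda))=g(\lambda)$. Equivalently, $K_*(\lambda)=K_0(g(\lambda))$ is a formal curve of fixed points of $\cR$. The same definition applies to the bulk theory alone. Our third main result is the following.

{\it
\begin{itemize}
\item[(a)] Every exactly marginal curve agrees, to any prescribed order, with one for which $K_*(\lambda)$ converges. If the boundary condition has no marginal field, every such curve of the bulk theory extends uniquely to the theory with boundary.
\item[(b)] Along a convergent curve there are holomorphic bare couplings $\gB(\lambda,s)$, independent of $N$, for which $Z_\epsilon$ tends to a holomorphic function of $\lambda$.
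\item[(c)] Let $\Delta$ be a bulk or boundary dimension of multiplicity $d$. There is a holomorphic $d\times d$ matrix $h(\lambda)$ with $h(0)=\Delta\cdot{\bf 1}$, and a corresponding multiplet of $d$ renormalised fields. The correlators $G$ of such multiplets have limits as $\epsilon\to0$ that are holomorphic in $\lambda$ and obey
\begin{equation}\label{scaling}
G(Lw_1,\dots,Lw_k;L\Sigma)=G(w_1,\dots,w_k;\Sigma)\,\bigl(L^{-h_1(\lambda)}\otimes\cdots\otimes L^{-h_k(\lambda)}\bigr)\ .
\end{equation}
\end{itemize}}
\noindent All statements refer to a neighbourhood of $\lambda=0$, which in (c) may depend on the number and the dimensions of the inserted fields.

\subsubsection{The fixed points}

Let $P_{\rm m}$ be the spectral projection of $\Lambda$ for the eigenvalue $1$. Its rank is the number of marginal couplings. On the complement of its range $\Lambda-1$ is invertible. By the implicit function theorem, the equation $(1-P_{\rm m})(\cR(K)-K)=0$ has a unique small solution $K=\mathsf K(u)$ with given $u=P_{\rm m}K$, and this solution is holomorphic in $u$. The fixed point condition thus reduces to finitely many holomorphic equations in finitely many variables,
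\begin{equation}\label{B}
\mathcal B(u)\equiv P_{\rm m}\bigl(\cR(\mathsf K(u))-\mathsf K(u)\bigr)=0\ .
\end{equation}
The same reduction holds for formal series, so an exactly marginal curve gives a formal solution $u(\lambda)$ of (\ref{B}).

Artin's theorem \cite{Artin} states that a formal solution without constant term of a finite system of convergent equations agrees, to any given order, with a convergent solution. This proves the first part of (a). Note that if all marginal directions are exactly marginal, then $\mathcal B\equiv0$ and every convergent $u(\lambda)$ will do.

If there is no marginal boundary field, the derivative of the new $K^\partial$ with respect to the old one does not have $1$ in its spectrum. The fixed point equation for $K^\partial$ then has a unique small solution, which is holomorphic in $K^{\rm bulk}$. This proves the second part of (a). If marginal boundary fields are present, the boundary components of (\ref{B}) are the obstructions to such an extension.

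\subsubsection{The continuum limit}

For (b) we look for a trajectory $K_{n-N}=K_*(\lambda)+\delta_n$ with $\sup_{n\geq0}q^{-n}\|\delta_n\|<\infty$. Here $q<1$ is larger than the spectral radius of $\Lambda(1-P)$. The equations for $\gB\in E_0$ and $(\delta_n)$ are
\begin{equation}\label{stable}
K_*+\delta_0=\iota_s(\gB)\ ,\qquad\delta_{n+1}=\cR(K_*+\delta_n)-\cR(K_*)\ .
\end{equation}
They are holomorphic on this space of sequences, and do not involve $N$. Their linearisation at $\lambda=0$ is
\begin{equation}
\delta_0-\iota'_s\gB=r\ ,\qquad\delta_{n+1}-\Lambda\delta_n=r_n\ .
\end{equation}
The decay condition forces $P\delta_n=-\sum_{i\geq n}\Lambda^{n-i-1}Pr_i$. This fixes $\gB$ through (\ref{transv}), and $(1-P)\delta_n$ then follows as in (\ref{down}). The linearisation therefore has a bounded inverse, uniformly in $s$, and the implicit function theorem solves (\ref{stable}).

It follows that $V_j$ is uniformly small, and that it tends to the one-disc part of $K_*$ for fixed $j$. On the cylinder, (\ref{U}) then maps a small ball into itself, with Lipschitz constant at most $\frac34$ in $U$. For two cut-offs with $N,\tilde N\geq n$ we obtain
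\begin{equation}\label{cauchy}
\|U_0-\tilde U_0\|\leq C\bigl(\tfrac34\bigr)^n+C\max_{-n\leq j\leq0}\|V_j-\tilde V_j\|\ .
\end{equation}
Hence $U_0$ and $Z_\epsilon$ converge uniformly in $\lambda$, which proves (b). The limit depends only on the limiting $V_j$. Its Taylor series is therefore the perturbation series of section~\ref{ren}, evaluated on $g(\lambda)$.

\subsubsection{The scaling dimensions}

For large $A$, the number $L^{-\Delta}$ is an isolated eigenvalue of $M(0)$, and its eigenvectors are the $d$ fields of dimension $\Delta$. The corresponding spectral projection of $M(K_*(\lambda))$ is holomorphic in $\lambda$ \cite{Kato}. Applying it to these fields, we obtain a holomorphic basis $\mathbf J_*(\lambda)$ of its range. We define $h(\lambda)$ by
\begin{equation}\label{h}
M(K_*(\lambda))\,\mathbf J_*(\lambda)=\mathbf J_*(\lambda)\,L^{-h(\lambda)}\ ,\qquad h(0)=\Delta\cdot{\bf 1}\ .
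\end{equation}

In the cut-off theory we insert $\mathbf O_{\rm B}L^{Nh(\lambda)}$, in units of $l_{-N}$. Here $\mathbf O_{\rm B}$ is a $d$-tuple of fields of dimension at most $\Delta$. We absorb one factor of $L^{h}$ into the marked activity at each step, so that
\begin{equation}
\mathbf J_{n+1}=M(K_*+\delta_n)\,\mathbf J_n\,L^{h}\ .
\end{equation}
We require $\mathbf J_n-\mathbf J_*=O(q^n)$, increasing $q<1$ if necessary. This is a linear system for $\mathbf O_{\rm B}$ and the sequence $\mathbf J_n-\mathbf J_*$, whose inhomogeneous term is $O(q^n)$ by (\ref{h}). At $\lambda=0$ it is invertible by the argument used for (\ref{stable}), with $L^\Delta M(0)$ in place of $\Lambda$. It therefore has a holomorphic solution $\mathbf O_{\rm B}(\lambda,s)$ for small $\lambda$.

For small sources and large $A$, the estimate (\ref{cauchy}) now applies to the marked activities as well. The correlators thus have holomorphic limits. Finally, multiplying $\Sigma$, the $w_i$ and $\epsilon$ by $L$ preserves $s$ and replaces $N$ by $N-1$. In units of the cut-off, only the factors $L^{Nh_i}$ change. This gives (\ref{scaling}) and completes the proof of (c).

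At short distance the two-point functions of a multiplet with its conjugate are non-degenerate for $\lambda=0$, and hence for small $\lambda$. The eigenvalues of $h(\lambda)$ are therefore the scaling exponents of non-vanishing correlators. A non-degenerate dimension is given by a convergent power series in $\lambda$, and a degenerate one splits into convergent Puiseux series.

\section{Some explicit examples}

\subsection{The first order shift of boundary dimensions}

As a check, let us compute $h'(0)$ for a boundary multiplet, when the bulk is deformed by $\lambda\phi$ and there is no marginal boundary field. We write the bulk to boundary OPE, including descendants, as $\phi(x+iy)=\sum_aB^ay^{\Delta_a-2}O_a(x)$. To first order, $K_*$ consists of the field $\phi$ at heights $y\geq1$ together with boundary couplings $\mu^a$. The fixed point condition is
\begin{equation}
\mu^a=L^{1-\Delta_a}\Bigl(\mu^a+B^a\int_1^Ly^{\Delta_a-2}dy\Bigr)\ ,\qquad\hbox{so that}\qquad\mu^a=\frac{B^a}{\Delta_a-1}\ .
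\end{equation}
The boundary term is thus the finite part (f.p.) of $\int_0^1dy\,\phi(x+iy)$.

Let $\psi_p$, $\psi_q$ belong to the multiplet. The functional $J\mapsto\int J(dX)\langle\psi_p|F_X\rangle$ is a left eigenvector of $M(0)$ with eigenvalue $L^{-\Delta}$. It is bounded, because the coefficient of $\psi_p$ in $F_X$ grows at most like a power of $|X|$ by (\ref{ope}). The polymer that represents $\phi(z)$ meets the marked half disc precisely if $z$ lies in
\begin{equation}
\Omega=\{y\geq1,\ |z|<\rho+1\}\cup\{y<1,\ |x|<2\rho\}\ ,
\end{equation}
and the two closures meet precisely if $z\in L\Omega$. First order perturbation theory for (\ref{h}) therefore gives
\begin{equation}
-h'(0)_{pq}\,\log L={\rm f.p.}\int_{L\Omega\setminus\Omega}d^2z\,\langle\psi_p|\phi(z)|\psi_q\rangle\ .
\end{equation}
The integrand is homogeneous of degree $-2$, so the radial integral gives $\log L$ on every ray. The expansion of the integrand near the boundary has no $1/y$ term, and the finite part may equally be taken in the angle. Hence
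\begin{equation}\label{first}
h'(0)_{pq}=-\,{\rm f.p.}\int_0^\pi d\vartheta\,\langle\psi_p|\phi(e^{i\vartheta})|\psi_q\rangle\ .
\end{equation}
For $p=q$ this is the formula of \cite[section 2.3]{GKS}. As it must, the dependence on $\rho$ and $L$ has dropped out.

\subsection{The Neumann brane and minimal models}

Our construction respects an abelian internal symmetry if the basis fields have definite charge. Only neutral marginal boundary fields then matter in part (a) of section~\ref{marg}. For a Neumann brane on a circle of generic radius, the only marginal boundary field is $\partial X$, which is odd under $X\mapsto-X$. The brane therefore follows the radius modulus $\phi=2\partial X\bar\partial X$. For $\psi=e^{ikX}$ the integrand in (\ref{first}) is $-2k^2+1/(4\sin^2\vartheta)$, in the conventions of \cite{GKS}. This gives $h'(0)=2\pi k^2$, in agreement with the variation of $h=k^2$ with the radius.

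As an example for section~\ref{rel}, consider the $m$-th unitary minimal model perturbed by $\phi_{1,3}$, for which $y=4/(m+1)$. Counterterms to the action can occur up to order $(m+1)/2$, so for large $m$ the divergences overlap at many orders. Nevertheless the renormalised series converges for sufficiently small $|\lambda|R^{y}$, where $\lambda$ is the dimensionful coupling. This remains true when arbitrary relevant boundary fields are switched on.

\section{Conclusions}

We have shown that bulk-boundary conformal perturbation theory is renormalisable to all orders, and that it converges for relevant and for exactly marginal perturbations. Apart from the OPE, the only essential input was the bound (\ref{stab}). Its proof uses unitarity and the equality of the two channels at genus one.

Some questions remain open. We have not treated non-unitary or non-compact theories, or boundary changing fields. Our constants are far from optimal, and give no useful estimate of the radius of convergence. For marginal couplings with non-vanishing beta function we have proven renormalisability only, and we do not expect convergence there. Finally, at the fixed points we have established covariance under dilatations by powers of $L$. This suffices to define the scaling dimensions, but we have not derived the full conformal Ward identities of the deformed theory. It would be interesting to show that the deformed theory again satisfies (A1)--(A3), since the construction could then be iterated along the conformal manifold.

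\end{document}
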